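\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainmain}{Main Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\newtheorem*{question}{Questions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}(0)}

\begin{document}

\title[Weak Tits Alternative and the Tits boundary]{Weak Tits Alternative for $\CAT$ groups with polyhedral Tits boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group acting geometrically on a $\CAT$ space of any dimension is virtually abelian or contains a nonabelian free group, unless the boundary has a minimal invariant subset that is nowhere locally separable in the Tits metric. The exception cannot occur if the Tits boundary is a polyhedral complex, or any finite union of manifolds.

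We also find nonabelian free subgroups in groups that act cocompactly on a thick top-dimensional subcomplex, with finite holonomy, of a $\CAT$ complex of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

A group satisfies the \emph{Tits Alternative} if its finitely generated subgroups without nonabelian free subgroups are all virtually solvable. Linear groups do \cite{Tits}, and it is a long-standing question whether $\CAT$ groups do \cite[Quest~2.8]{Bes}. Even the \emph{Weak Tits Alternative}, which concerns only the group itself and not its subgroups, is open for $\CAT$ groups. It holds if there is a rank one element \cite[\S III.3]{Bal}, and for groups acting geometrically on $2$-dimensional complexes \cite{BB}. The full alternative holds for cubical groups \cite{SW}. Osajda and Przytycki proved it for $2$-dimensional recurrent complexes \cite{OP1}, and then for all $2$-dimensional $\CAT$ complexes \cite{OP2}. For general $\CAT$ groups, it was shown only recently that torsion subgroups are finite \cite{HIJKW}.

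\medskip

Here we construct free subgroups in arbitrary dimension. Let $X$ be a proper $\CAT$ space on which a group $G$ acts \emph{geometrically}, that is, properly and cocompactly by isometries. A subset of the boundary $\partial X$ is \emph{minimal} if it is minimal among the nonempty $G$-invariant subsets that are closed in the cone topology. A metric space is \emph{locally separable} if each point has a separable neighbourhood, and \emph{nowhere locally separable} if no point has one.

\begin{mainmain}
Let $G$ act geometrically on a proper $\CAT$ space $X$. Then
\begin{enumerate}[(i)]
\item $G$ is virtually abelian, or
\item $G$ contains a nonabelian free group, or
\item some minimal subset of $\partial X$ is nowhere locally separable in the Tits metric.
\end{enumerate}
\end{mainmain}

We know of no action satisfying (iii). The Tits boundary as a whole is rarely separable, and it need not be locally separable: in a thick building, uncountably many chambers may share a panel. However, branching of that kind is confined to lower-dimensional strata, and this is enough to exclude~(iii).

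\begin{main}
\label{main:poly}
Let $G$ act geometrically on a proper $\CAT$ space $X$. Suppose that the Tits boundary of $X$ is a union of finitely many locally separable subspaces (e.g.\ it is a spherical polyhedral complex with finitely many isometry types of cells). Then $G$ is virtually abelian or contains a nonabelian free group.
\end{main}

The usual approach to the Weak Tits Alternative goes through rank rigidity: one either finds a rank one element, or identifies $X$ as a building, a symmetric space, or a product. Ballmann and Buyalo \cite{BBu} find rank one elements using minimal subsets of $\partial X$ and pairs of points at Tits distance $>\pi$. Stadler \cite{Sta} identifies $X$ when it has a periodic flat not bounding a flat half-space, and all geodesics lie in flats of that dimension. Our proof does neither. We do not assume that $X$ is a complex, that it is geodesically complete, or that it has periodic flats. The closest earlier work is that of Guralnik and Swenson \cite{GS}, whose `pulling' and `folding' of the boundary we use throughout.

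Our second result concerns groups that need not act cocompactly. In \cite{OP1}, free subgroups come from \emph{thick} invariant cocompact subcomplexes, and it is suggested there that this might extend to higher dimensions. We confirm this for subcomplexes with finite holonomy; see Section~\ref{sec:thick} for the definitions. An action is \emph{almost free} if the cell stabilisers have uniformly bounded order, and it is \emph{without inversions} if they fix their cells pointwise.

\begin{main}
\label{main:thick}
Let $X$ be an $n$-dimensional $\CAT$ complex built of Euclidean simplices of finitely many isometry types. Let $G$ act on $X$ almost freely and without inversions. If $X$ has a thick $G$-invariant cocompact subcomplex with finite holonomy, then $G$ contains a nonabelian free group.
\end{main}

The holonomy is always finite if $X$ folds onto a Euclidean Coxeter simplex (Example~\ref{exa:alcove}). Unlike in \cite{OP1}, we do not require a finite system of billiard trajectories.

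These results fall short of the Tits Alternative for $\CAT$ groups in two respects. We do not exclude case (iii) in general. Moreover, the Main Theorem concerns the cocompact group itself, and for other subgroups we have only Theorem~\ref{main:thick}.

\begin{question}
Does case (iii) of the Main Theorem ever occur? Does Theorem~\ref{main:poly} hold for all subgroups of $G$? Is the assumption on the holonomy needed in Theorem~\ref{main:thick}?
\end{question}

\medskip

\noindent\textbf{Idea of proof of the Main Theorem.}
We play ping-pong on a minimal set $M\subseteq\partial X$. In higher rank, the available estimate (Lemma~\ref{lem:pi}) says only that a long element of $G$ sends an open set close to a Tits ball, rather than close to a point. Along a long word the radius of that ball might grow without control. So we need elements that shrink entire Tits balls.

If $G$ is not virtually abelian, then we can choose $M$ so that its finite subsets can be shrunk to points. By a Baire category argument, its separable closed subsets can be shrunk as well. Thus, outside case~(iii), some Tits ball of $M$ can be shrunk.

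This says nothing about the inverses of the shrinking elements, and we handle inverses in two steps. First, consider an element $g$ that moves far in a generic direction of a maximal flat. Both $g$ and $g^{-1}$ send an open subset of $M$ close to a \emph{small} Tits ball, although the direction itself might be far from $M$. Secondly, a minimax argument produces random elements of $G$ that shrink any prescribed small Tits ball with high probability. If $f,f'$ are two independent such elements, then both $f'f^{-1}$ and its inverse shrink prescribed balls, because $G$ acts on the Tits boundary by isometries. Alternating these two kinds of elements gives a free group.

\smallskip

\noindent\textbf{Organisation.}
Section~\ref{sec:limit} studies limits of elements of $G$ on $\partial X$ and constructs $M$. Section~\ref{sec:compress} contains the proofs of the Main Theorem and of Theorem~\ref{main:poly}. Section~\ref{sec:thick}, which is independent of the others, is devoted to Theorem~\ref{main:thick}.

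\section{Limit maps}
\label{sec:limit}

In this section and the next, $G$ acts geometrically on an unbounded proper $\CAT$ space $X$ with basepoint $x$. (If $X$ is bounded, then $G$ is finite.) Topological notions on $\partial X$, such as open, closed, and convergent, refer to the cone topology, which is compact and metrisable. Balls, Lipschitz maps, and separability refer to the angular metric $\angle(\xi,\eta)=\sup_{y\in X}\angle_y(\xi,\eta)$, which is the Tits metric truncated at $\pi$. We write $B(\xi,\theta)$ for the closed ball. Points at distance $\pi$ are \emph{antipodes}.

\begin{rem}
\label{rem:angles}
We use the following facts \cite[II.9.2, II.9.3, II.9.5]{BH}.
\begin{enumerate}[(a)]
\item For fixed $y\in X$, the function $\angle_y$ is continuous on pairs of points of $(X\cup\partial X)-\{y\}$.
\item For $y\neq y'$ in $X$ and $\zeta\in\partial X$ we have $\angle_y(y',\zeta)+\angle_{y'}(y,\zeta)\leq\pi$. In the case of equality, the ideal triangle $yy'\zeta$ spans a flat half-strip.
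\item The function $\angle$ is lower semicontinuous on $\partial X\times\partial X$. Hence balls are closed, the sets $\{\angle(\cdot,\xi)>\theta\}$ are open, and by compactness each neighbourhood of $\xi$ contains a ball of positive radius centred at $\xi$.
\end{enumerate}
\end{rem}

We say that sets $A_i\subseteq\partial X$ \emph{accumulate in} $B$ if for any $\zeta_i\in A_i$ all accumulation points of $(\zeta_i)$ lie in $B$. Then each open set containing $B$ contains $A_i$ for large $i$. The next lemma is the $\pi$-convergence of Papasoglu and Swenson \cite{PS}.

\begin{lemma}
\label{lem:pi}
Let $g_i\in G$ satisfy $g_ix\to p\in\partial X$ and $g_i^{-1}x\to n\in\partial X$. If $A\subseteq\partial X$ is closed and $\angle(\cdot,n)\geq\pi-\theta$ on $A$, then $g_iA$ accumulate in $B(p,\theta)$.
\end{lemma}

\begin{proof}
Let $\zeta_i\in A$ with $\zeta_i\to\zeta$ and $g_i\zeta_i\to\eta$. For $y,y'\in X$, Remark~\ref{rem:angles}(b) applied to $y,g_i^{-1}y',\zeta_i$ gives
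\[
\angle_y(g_i^{-1}y',\zeta_i)+\angle_{y'}(g_iy,g_i\zeta_i)\leq\pi.
\]
In the limit, $\angle_y(n,\zeta)+\angle_{y'}(p,\eta)\leq\pi$. Taking suprema over $y$ and $y'$ we get $\angle(n,\zeta)+\angle(p,\eta)\leq\pi$.
\end{proof}

\begin{definition}
\label{def:pull}
A \emph{limit map} is a map $\partial X\to\partial X$ in the closure $\E$ of the image of $G$ for the topology of pointwise convergence. The set $\E$ is compact and closed under composition (it is the enveloping semigroup of the action). Limit maps preserve closed $G$-invariant sets, and they are $1$-Lipschitz by Remark~\ref{rem:angles}(c).

Let $c$ be a geodesic ray ending at $\xi$. Choose $t_i\to\infty$ and $g_i\in G$ so that the rays $g_ic(t_i+\cdot)$ converge to a line, with endpoints $\ell^-,\ell^+$. This is possible by cocompactness. We call such a sequence $(g_i)$, or any of its accumulation points $\omega\in\E$, a \emph{pulling from $\xi$}. We have $g_i^{-1}x\to\xi$, $g_ix\to\ell^-$, and $\omega\xi=\ell^+$.
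\end{definition}

For a pulling $\omega$ from $\xi$ and any $\zeta\in\partial X$ we have
\begin{equation}
\label{eq:pull}
\angle(\omega\zeta,\ell^+)=\angle(\zeta,\xi),\qquad \angle(\omega\zeta,\ell^-)=\pi-\angle(\zeta,\xi).
\end{equation}
Indeed, the inequality $\leq$ holds in the first formula since $\omega$ is $1$-Lipschitz, and in the second by Lemma~\ref{lem:pi}. Both are equalities since $\angle(\ell^-,\ell^+)=\pi$.

Let $r\geq 1$ be the maximal dimension of a flat in $X$. It is finite, since there is a uniform bound on the size of $1$-separated subsets of unit balls in $X$. We identify the boundary of an $r$-flat with the unit sphere of $\R^r$.

\begin{rem}
\label{rem:parallel}
Let $F$ be an $r$-flat and let $e_1,\ldots,e_r\in\partial F$ be an orthonormal basis. Let $P_j$ be the union of all lines from $-e_j$ to $e_j$, and let $P=\bigcap_jP_j$. Then $P$ splits as $\R^r\times C$ with $C$ bounded and with $F$ one of the slices $\R^r\times\{c\}$.

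Indeed, $P_1$ is closed and convex, and splits as $\R\times Y$ \cite[II.2.14]{BH}. For $j>1$, a line from $-e_j$ to $e_j$ meeting $P_1$ lies in $P_1$, and hence in some $\{t\}\times Y$. So the splitting of $P$ follows by induction. If $C$ were unbounded, then $X$ would contain a flat half-space of dimension $r+1$, and so by cocompactness an $(r+1)$-flat.

In particular, $\partial P=\partial F$, and $P$ is the union of all flats with boundary $\partial F$.
\end{rem}

Part (ii) of the following lemma is a variant of the folding in \cite{GS}.

\begin{lemma}
\label{lem:fold}
There is an $r$-flat whose boundary $S$ has the following properties for every $\mu\in S$.
\begin{enumerate}[(i)]
\item There are $g_i\in G$ with $g_ix\to\mu$ and $g_i^{-1}x\to-\mu$.
\item There is $\rho_\mu\in\E$ that has image $S$, fixes $S$ pointwise, and satisfies $\angle(\rho_\mu\zeta,\mu)=\angle(\zeta,\mu)$ for all $\zeta\in\partial X$.
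\end{enumerate}
\end{lemma}

\begin{proof}
The group $G\times\R^r$ acts on the space of isometric embeddings $\R^r\to X$, with $\R^r$ translating the domain. The action of $G$ is cocompact, so by Zorn's lemma there is a minimal nonempty closed invariant set $\mathcal F$. Choose $F\in\mathcal F$, and identify the unit sphere with its image $S$ under the boundary map $\partial F$.

Given $\mu$, choose $t_i\to\infty$ and $f_i\in G$ so that $f_iF(t_i\mu+\cdot)$ converge to some $F'\in\mathcal F$. Thus $(f_i)$ is a pulling from $\mu$ with $\ell^\pm=\partial F'(\pm\mu)$. By minimality, there are $h_j\in G$ and $v_j\in\R^r$ with $h_jF'(v_j+\cdot)\to F$. For fixed $j$ and $i\to\infty$ we have $(h_jf_i)^{-1}x\to\mu$ and $h_jf_ix\to h_j\ell^-$. Since $h_j\ell^-\to-\mu$, a diagonal sequence of the elements $(h_jf_i)^{-1}$ satisfies~(i).

For (ii), let
\[
L_\mu=\{\zeta\in\partial X \colon \angle(\zeta,\mu)+\angle(\zeta,-\mu)=\pi\}.
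\]
By the triangle inequality, a $1$-Lipschitz map fixing $\pm\mu$ sends $L_\mu$ into itself and preserves $\angle(\cdot,\mu)$ on $L_\mu$. Let $\omega,\omega'\in\E$ be accumulation points of $(f_i),(h_j)$, and set $\omega_\mu=\omega'\omega$. Then $\omega_\mu$ fixes $S$ pointwise. By~\eqref{eq:pull} and the triangle inequality, $\omega_\mu$ sends $\partial X$ into $L_\mu$ and preserves $\angle(\cdot,\mu)$. Complete $\mu=e_1$ to an orthonormal basis and set $\rho_\mu=\omega_{e_r}\cdots\omega_{e_1}$. This map fixes $S$, preserves $\angle(\cdot,\mu)$, and has image in $\bigcap_jL_{e_j}$.

It remains to show that each $\zeta\in\bigcap_jL_{e_j}$ lies in $S$. At each point $y$ of the line $F(\R e_j)$, the angles $\angle_y(\zeta,\pm e_j)$ sum to at least $\pi$, so they equal $\angle(\zeta,\pm e_j)$. By Remark~\ref{rem:angles}(b), either $\zeta=\pm e_j$, or the rays from that line to $\zeta$ fill a flat half-plane. Hence the ray from $F(0)$ to $\zeta$ lies in all the $P_j$ of Remark~\ref{rem:parallel}, and so $\zeta\in\partial P=S$.
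\end{proof}

From now on we fix such a sphere $S$. The set $K$ in the next proof is `incompressible' in the sense of \cite{GS}. The role of antipodes in such sets was observed in \cite{GS} and \cite{Ric}.

\begin{lemma}
\label{lem:M}
If $G$ is not virtually abelian, then there is an infinite minimal set $M\subseteq\partial X$ and a limit map that is constant on $M$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of restrictions to $S$ of the limit maps sending $S$ into $S$. It is a compact semigroup of $1$-Lipschitz maps. Like every compact topological semigroup, it has an idempotent $u$ such that $H=u\Sigma u$ is a group with identity $u$ \cite[Thm~1.59 and Cor~2.6]{HS}. Let $K=uS$. The group $H$ acts on $K$ by $1$-Lipschitz maps, hence by isometries.

Let $\rho$ be any of the maps $\rho_\mu$. Then $e=u\rho$ is a limit map that has image $K$ and fixes $K$ pointwise. For each $\omega\in\E$, the map $e\omega$ agrees on $K$ with the element $u(\rho\omega|_S)u$ of $H$. In particular, every limit map is isometric on $K$.

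Since $K$ is the fixed point set of a $1$-Lipschitz map of $S$, it contains the arc between any two of its points that are not antipodes. Thus the cone $\R_{\geq0}K\subseteq\R^r$ is convex.

Suppose first that this cone is a linear subspace. Let $\zeta\in\partial X$ and $k=e\zeta$, so that $\pm k\in K$. For a pulling $\omega$ from $\zeta$, formula~\eqref{eq:pull} gives
\[
\pi=\angle(\omega k,\omega(-k))\leq\angle(\omega k,\ell^-)+\angle(\omega(-k),\ell^-)=2\pi-\angle(k,\zeta)-\angle(-k,\zeta).
\]
Hence $\zeta\in L_k$. Since $e$ fixes $\pm k$, we get $\angle(\zeta,k)=\angle(e\zeta,k)=0$. This shows that $\partial X=K=S$. Consequently, $G$ preserves $P=\R^r\times C$ from Remark~\ref{rem:parallel} and permutes its slices. It then preserves the slice over the circumcentre of $C$, and so it acts geometrically on $\R^r$. By the Bieberbach theorem, $G$ is virtually abelian, contrary to our assumption.

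Thus the cone is not a subspace, and its relative interior does not contain $0$. The barycentre of its intersection with the unit ball lies in that relative interior, and so determines a point $k\in K$ with $-k\notin K$. Isometries of $K$ extend linearly to the cone, so $H$ fixes $k$. Let $M=\overline{Gk}=\E k$. For every $\omega\in\E$ we have $e\omega k=k$. Hence $e$ is constant on $M$ with value $k$, which also implies that $M$ is minimal.

Finally, suppose that $M$ is finite. Then $e$ permutes $M$, so $M=\{k\}$. Let $(g_i)$ be a pulling from $k$ along a ray $c$. Each element $s$ of a finite generating set of $G$ fixes $k$, and so has bounded displacement along $c$. By properness, after passing to a subsequence, each $g_isg_i^{-1}$ is independent of $i$. Replacing $g_i$ by $g_1^{-1}g_i$, we can thus assume that all $g_i$ are central. Then $\ell^-=\lim g_ix$ is fixed by $G$, so $\ell^-=e\ell^-\in K$. But $\ell^-$ is an antipode of $\ell^+=k$, contradicting $-k\notin K$.
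\end{proof}

\section{Compressible sets}
\label{sec:compress}

Assume that $G$ is not virtually abelian, and fix $M$ as in Lemma~\ref{lem:M}. We write $B_M(\xi,\theta)=B(\xi,\theta)\cap M$. Open subsets of $M$ are understood in the relative topology.

\begin{definition}
A closed set $A\subseteq M$ is \emph{compressible} if every nonempty open subset of $M$ contains a $G$-translate of $A$.
\end{definition}

By minimality, $A$ is compressible as soon as some translates of $A$ accumulate in a single point. In particular, by Lemma~\ref{lem:M} all finite subsets of $M$ are compressible. The Main Theorem will follow from the next two statements.

\begin{lemma}
\label{lem:separable}
Every separable closed subset $A\subseteq M$ is compressible.
\end{lemma}

\begin{prop}
\label{prop:free}
If $B_M(z,\eps_0)$ is compressible for some $z\in M$ and $\eps_0>0$, then $G$ contains a nonabelian free group.
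\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:separable}]
Let $N\subseteq\partial X$ be the $G$-invariant set of points that have an antipode in $M$. It is nonempty, since it contains $\ell^-$ for any pulling from a point of $M$. We claim that for all $\zeta\in M$ and $\eps>0$, the open subset $\{\angle(\cdot,\zeta)>\pi-\eps\}$ of $\overline N$ is dense in $\overline N$.

To see this, let $n\in N$ have an antipode $\zeta_0\in M$, and let $V$ be an open neighbourhood of $n$. Choose $0<\delta<\eps$ with $B(n,\delta)\subseteq V$. Choose $g_i\in G$ with $g_i^{-1}x\to n$, such that $g_ix$ and $g_i\zeta$ converge to some $p$ and $\zeta'\in M$. By Lemma~\ref{lem:pi} we have $g_i\zeta_0\to p$, so $p\in M$. The pair $\{p,\zeta'\}$ is compressible, so some $h\in G$ moves it into the neighbourhood $\{\angle(\cdot,n)>\pi-\delta\}$ of $\zeta_0$. Then $m=h^{-1}n\in N$ satisfies
\[
\angle(m,p)>\pi-\delta,\qquad \angle(m,\zeta')>\pi-\delta.
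\]
By the first inequality and Lemma~\ref{lem:pi} for $(g_i^{-1})$, we have $g_i^{-1}m\in V$ for large $i$. By the second inequality, $\angle(g_i^{-1}m,\zeta)=\angle(m,g_i\zeta)>\pi-\eps$ for large $i$. This proves the claim.

By the Baire category theorem, some $n\in\overline N$ is an antipode of all points of a countable $\angle$-dense subset of $A$, hence of all points of $A$. Choose $g_i$ with $g_i^{-1}x\to n$ and $g_ix$ convergent. By Lemma~\ref{lem:pi} with $\theta=0$, the sets $g_iA$ accumulate in a single point.
\end{proof}

Proposition~\ref{prop:free} requires two lemmas, one for each kind of element in the ping-pong. The first does not use the hypothesis of the proposition.

\begin{lemma}
\label{lem:long}
There are distinct $z_+,z_-\in M$ and a sequence $g_i\in G$ with the following property. For each $0<\eps<\angle(z_+,z_-)$ there are nonempty open $U_\pm\subseteq M$ such that
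\begin{enumerate}[(i)]
\item $\overline U_\pm$ is disjoint from $B(z_\mp,\eps)$, and
\item $g_i^{\pm1}U_\pm$ accumulate in $B_M(z_\pm,\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=M\cap S$. It equals $\rho_\mu M$ for every $\mu\in S$, so it is nonempty. If $Q$ were a single point $q$, then for all $\zeta\in M$ we would have $\angle(\zeta,q)=\angle(\rho_q\zeta,q)=0$. Since $M$ is infinite, this shows that $|Q|\geq2$.

The function $v\mapsto\max_{q\in Q}\langle v,q\rangle$ on $\R^r$ is convex, so it is differentiable almost everywhere. Where it is differentiable, the maximising $q$ is unique. Hence there is $\lambda\in S$ such that $\pm\lambda$ have unique nearest points $z_\pm$ in $Q$. These are the unique maximum and the unique minimum of $\langle\lambda,\cdot\rangle$ on $Q$, so they are distinct. By Lemma~\ref{lem:fold}(i) there are $g_i$ with $g_i^{\pm1}x\to\pm\lambda$.

We construct $U_+$; the construction of $U_-$ is symmetric. Let $\phi=\angle(\lambda,z_+)$. Since $Q$ is compact, there is $\delta>0$ with $Q\cap B(\lambda,\phi+\delta)\subseteq B(z_+,\eps)$. The key point is that the same holds with $M$ in place of $Q$:
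\begin{equation}
\label{eq:nearest}
B_M(\lambda,\phi+\delta)\subseteq B(z_+,\eps).
\end{equation}
Indeed, let $\zeta\in B_M(\lambda,\phi+\delta)$. The $1$-Lipschitz map $\rho_{z_+}$ fixes $\lambda$, so it sends $\zeta$ into $Q\cap B(\lambda,\phi+\delta)$. Thus $\angle(\zeta,z_+)=\angle(\rho_{z_+}\zeta,z_+)\leq\eps$.

We have $\angle(z_+,-\lambda)=\pi-\phi$ and $z_+\notin B(z_-,\eps)$. So $z_+$ has an open neighbourhood $U_+$ in $M$ satisfying (i), with $\angle(\cdot,-\lambda)>\pi-\phi-\delta$ on $\overline U_+$. Then (ii) follows from Lemma~\ref{lem:pi} and~\eqref{eq:nearest}.
\end{proof}

The second lemma uses two standard devices. The argument with a maximal atom comes from \cite[\S VI.1]{Mar}. The Hahn--Banach argument is the one behind the averaging criteria for $C^*$-simplicity in \cite{Haa,Ken}.

\begin{lemma}
\label{lem:random}
Under the hypothesis of Proposition~\ref{prop:free}, the following holds for all sufficiently small $\eps>0$. For each nonempty open $U\subseteq M$ and each $\eta>0$, there is a finitely supported probability measure $m$ on $G$ such that
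\[
m\{f\in G \colon fB_M(y,\eps)\subseteq U\}>1-\eta\qquad\text{for all }y\in M.
\]
\end{lemma}

\begin{proof}
We first find a nonempty open $O\subseteq M$ with compressible closure. Let $(g_i)$ be a pulling from $z$, so that $\ell^+\in M$. Let $O$ be an open neighbourhood of $\ell^+$ in $M$ with $\angle(\cdot,\ell^-)>\pi-\eps_0$ on $\overline O$. By Lemma~\ref{lem:pi}, the sets $g_i^{-1}\overline O$ accumulate in $B_M(z,\eps_0)$. So if $h$ moves $B_M(z,\eps_0)$ into an open set, then $hg_i^{-1}$ moves $\overline O$ into it for large $i$. Thus $\overline O$ is compressible.

Next, let $\nu$ be a Borel probability measure on $M$. We claim that the weak$^*$ closure $\overline{G\nu}$ contains all Dirac measures on $M$. The function $(\nu',y)\mapsto\nu'\{y\}$ is upper semicontinuous on the compact set $\overline{G\nu}\times M$. Let its maximum $a$ be attained at $(\nu',y)$. If $a<1$, then the support of $\nu'$ contains some $y'\neq y$. Since $\{y,y'\}$ is compressible, it lies in a translate $O'$ of $O$, and $\nu'(O')>a$. Compressing $\overline{O'}$ to a point, we obtain in the limit a measure in $\overline{G\nu}$ with an atom of mass $>a$. This is a contradiction, so $a=1$, and the claim follows from the minimality of $M$.

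Now let $\eps$ be small enough that $B_M(\ell^+,\eps)\subseteq O$, and let
\[
U'=\{y\in M \colon B_M(y,\eps)\subseteq U\}.
\]
This set is open by Remark~\ref{rem:angles}(c) and the compactness of $M-U$. It is nonempty, since $U$ contains a translate of $O$. Choose a continuous $\psi\colon M\to[0,1]$ that vanishes outside $U'$ and attains the value $1$. By the claim,
\begin{equation}
\label{eq:sup}
\sup_{f\in G}\int\psi\circ f\,d\nu=1\qquad\text{for every probability measure }\nu\text{ on }M.
\end{equation}

Suppose that the convex hull of the functions $\psi\circ f$ is disjoint from the open convex set $\{\varphi\in C(M)\colon\min\varphi>1-\eta\}$. Then a nonzero continuous functional separates the two sets. It is bounded below on the latter, hence positive, and after scaling it is a probability measure contradicting~\eqref{eq:sup}. Thus there is a finitely supported probability measure $m$ with $\sum_fm(f)\psi(fy)>1-\eta$ for all $y\in M$. In particular, $fy\in U'$ with probability $>1-\eta$. Since $fB_M(y,\eps)=B_M(fy,\eps)$, the lemma follows.
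\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Take $\eps$ small enough for both Lemma~\ref{lem:long} and Lemma~\ref{lem:random}. In the notation of Lemma~\ref{lem:long}, set
\[
A_1=A_3=B_M(z_+,\eps),\quad W_1=W_3=U_-,\qquad A_2=A_4=B_M(z_-,\eps),\quad W_2=W_4=U_+.
\]
For $k=1,\ldots,4$, let $m_k$ be given by Lemma~\ref{lem:random} for $U=W_k$ and $\eta=\frac1{12}$. Let $h_k$ be independent random elements of $G$ with $h_k^{-1}$ distributed according to $m_k$.

Let $j\neq k$. Whatever the value of $h_j$, the set $h_jA_j$ is of the form $B_M(y,\eps)$ with $y\in M$. So by independence we have $h_k^{-1}h_jA_j\subseteq W_k$ with probability $>\frac{11}{12}$. There are $12$ pairs $(j,k)$, so we can fix $h_1,\ldots,h_4$ with
\[
h_jA_j\subseteq h_kW_k\qquad\text{for all }j\neq k.
\]

By Lemma~\ref{lem:long}(i), the set $h_jA_j$ is disjoint from $h_j\overline W_j$. Choose an open neighbourhood $V_j$ of $h_jA_j$ in $M$ that is disjoint from $h_jW_j$ and contained in $h_kW_k$ for all $k\neq j$. The four sets $V_j$ are nonempty and pairwise disjoint. By Lemma~\ref{lem:long}(ii), for $g=g_i$ with $i$ large we have
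\[
gU_+\subseteq h_1^{-1}V_1\cap h_3^{-1}V_3,\qquad g^{-1}U_-\subseteq h_2^{-1}V_2\cap h_4^{-1}V_4.
\]
Set $a=h_1gh_2^{-1}$ and $b=h_3gh_4^{-1}$. Then
\begin{align*}
aV_j&\subseteq V_1\ \text{ for } j\neq2, & a^{-1}V_j&\subseteq V_2\ \text{ for } j\neq1,\\
bV_j&\subseteq V_3\ \text{ for } j\neq4, & b^{-1}V_j&\subseteq V_4\ \text{ for } j\neq3.
\end{align*}
Consequently, each nonempty reduced word in $a,b$ maps three of the sets $V_j$ into a single one, and so it is nontrivial in $G$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that (i) and (iii) fail. Then the set $M$ of Lemma~\ref{lem:M} has a point $z$ with $B_M(z,\eps_0)$ separable for some $\eps_0>0$. This ball is closed, so by Lemma~\ref{lem:separable} it is compressible. Proposition~\ref{prop:free} gives~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:poly}]
In this proof only, topological notions refer to the Tits metric. Let $Y_1,\ldots,Y_l$ be locally separable subspaces of $\partial X$. By the Main Theorem, it suffices to show that every nonempty $A\subseteq Y_1\cup\cdots\cup Y_l$ has a nonempty separable relatively open subset. We use induction on $l$, so we can assume that $A$ meets $Y_l$. Then $A$ has a nonempty relatively open subset $V$ with $V\cap Y_l$ separable. If $V\cap Y_l$ is dense in $V$, then $V$ is separable. Otherwise, we apply the induction hypothesis to $V-\overline{Y_l}$.

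In a polyhedral complex with finitely many isometry types of cells, the union of the open cells of any given dimension is locally Euclidean. So such a complex satisfies the hypothesis of the theorem.
\end{proof}

\section{Thick subcomplexes}
\label{sec:thick}

In this section $X$ and $G$ are as in Theorem~\ref{main:thick}. We call the $n$-simplices \emph{chambers} and the $(n-1)$-simplices \emph{panels}.

\begin{definition}
Let $Z\subseteq X$ be a union of finitely many $G$-orbits of chambers. The \emph{degree} $\deg y$ of a panel of $Z$, or of its interior point $y$, is the number of chambers of $Z$ containing it. It is finite since the action is almost free. We call $Z$ \emph{thick} if all its panels have degree $\geq2$ and some panel has degree $\geq3$.

A \emph{system of charts} is a family of isometric embeddings $\varphi_\sigma\colon\sigma\to\R^n$ of the chambers of $Z$ with $\varphi_{g\sigma}\circ g=\varphi_\sigma$ for $g\in G$. For distinct $\sigma,\sigma'$ sharing a panel, the \emph{transition map} is the isometry $T$ of $\R^n$ such that $\varphi_\sigma$ and $T\varphi_{\sigma'}$ agree on that panel and have images on its opposite sides. We say that $Z$ has \emph{finite holonomy} if, for some system of charts, the linear parts of the transition maps lie in a finite group $W<\mathrm O(n)$.
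\end{definition}

\begin{exa}
\label{exa:alcove}
Let $\Delta\subset\R^n$ be a fundamental simplex of a Euclidean Coxeter group. Suppose that there is a simplicial map $X\to\Delta$ that is isometric on each simplex; for $n=2$ compare the examples in \cite[\S2]{OP1}. Use this map as the chart on one chamber in each $G$-orbit. Then the transition maps lie in the group generated by the Coxeter group and the symmetries of $\Delta$. That group is crystallographic, so every $Z$ has finite holonomy.
\end{exa}

Fix a thick $Z$ with finite holonomy, and let $v_0\in\R^n$ be a unit normal, read in a chart, to a panel $\tau$ of degree $\geq3$. We use the Markov chain of Ballmann and Brin \cite{BB}, restricted to finitely many directions as in \cite{OP1}.

\begin{definition}
A \emph{state} is a triple $s=(y,\sigma,v)$, where $y$ is an interior point of a panel of a chamber $\sigma$ of $Z$, and $v$ is a unit vector at $y$ pointing into the interior of $\sigma$ and lying in $\pm Wv_0$ in the chart $\varphi_\sigma$. The state is \emph{special} if $\deg y\geq3$ and $v$ is perpendicular to the panel.

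Suppose that the segment in $\sigma$ issuing from $s$ ends at an interior point $y'$ of a panel. It extends straight into each of the other $\deg y'-1$ chambers of $Z$ at $y'$. The resulting states based at $y'$ are the \emph{successors} of $s$, and we pass to each of them with probability $\frac1{\deg y'-1}$. A \emph{trajectory} is a sequence $s_0,s_1,\ldots$ in which each state is a successor of the previous one.
\end{definition}

\begin{rem}
\label{rem:measure}
Near an interior point of a panel, $X$ is a union of half-spaces glued along their boundary. Thus the path traced by a trajectory is a local geodesic, hence a geodesic.

For a fixed chamber, panel, and direction, give the corresponding states the Lebesgue measure of the panel multiplied by the normal component of the direction. For almost every state, no trajectory starting from it hits the $(n-2)$-skeleton. Sliding across a chamber preserves this measure, and so does crossing a panel. Hence the measure is stationary, as in \cite[\S3]{BB}. Weighting the states by the inverses of the orders of their stabilisers, we obtain a finite stationary measure for the quotient chain on the $G$-orbits of states.
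\end{rem}

There are infinitely many orbits of states, so Poincar\'e recurrence gives only approximate returns. Exact returns come from the following count. We call a state $s$ \emph{reversible} if for some $g\in G$ there is a nontrivial geodesic segment whose directions at its two endpoints are $s$ and $gs$.

\begin{lemma}
\label{lem:reversible}
Almost every special state is reversible.
\end{lemma}

\begin{proof}
For a trajectory starting at $s_0=s$, let $N_m$ be the number of special states among $s_1,\ldots,s_m$. By the Birkhoff ergodic theorem for the quotient chain, almost every trajectory starting at a special state has $\lim N_m/m>0$. By Fatou's lemma, almost every special $s$ satisfies
\begin{equation}
\label{eq:linear}
\liminf_{m\to\infty}\tfrac1m\,\mathbb E_sN_m>0.
\end{equation}
Suppose that such an $s$ is not reversible. Let $R$ be the set of states that occur in trajectories starting in $Gs$.

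A state based at $y$ has at most $\deg y-1$ predecessors, lying in distinct chambers. A special state has at most one predecessor in $R$. Indeed, otherwise two geodesics issuing from $Gs$ would arrive at $y$ perpendicularly to the panel, through distinct chambers. Their union would be a geodesic, and $s$ would be reversible.

A trajectory $s_0,\ldots,s_m$ with $s_i$ based at $y_i$ has probability $\prod_{i=1}^m\frac1{\deg y_i-1}$. The factors corresponding to special states are at most $\frac12$. By the previous paragraph and induction on $m$, for each state $t$ we get
\begin{equation}
\label{eq:back}
\sum 2^{N_m}\prod_{i=1}^m\frac1{\deg y_i-1}\leq1,
\end{equation}
where the sum is over all trajectories $s_0,\ldots,s_m=t$ contained in $R$.

Let $D$ bound the orders of cell stabilisers. Each trajectory from $s$ to $Gt$ has a translate that ends at $t$ and is contained in $R$, and at most $D$ of them have the same translate. Thus~\eqref{eq:back} gives $\mathbb E_s2^{N_m}\leq Dq_m$, where $q_m$ is the number of $G$-orbits of states reached from $s$ in $m$ steps.

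To estimate $q_m$, unfold the chambers of a trajectory into $\R^n$, starting with the chart at $s$. The trajectory becomes a segment of a line depending only on $s$. The chamber $\sigma_m$ of $s_m$ is placed by $T\varphi_{\sigma_m}$, where $T$ is a product of $m$ transition maps. The orbit of $s_m$ is determined by $T$ and by the orbit of $\sigma_m$. There are finitely many transition maps, and since $W$ is finite they generate a virtually abelian group. Hence $q_m$ is bounded by a polynomial in $m$. By Jensen's inequality $\mathbb E_sN_m\leq\log_2(Dq_m)=O(\log m)$, which contradicts~\eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thick}]
By Lemma~\ref{lem:reversible}, there is an interior point $y$ of $\tau$ with three distinct reversible special states $s_1,s_2,s_3$ based at $y$. So for $i=1,2,3$ there is $g_i\in G$ such that the geodesic from $y$ to $g_iy$ has directions $s_i$ and $g_is_i$ at its endpoints. Translating it by $g_i^{-1}$, we see that the same holds with $g_i^{-1}$ in place of $g_i$.

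Consider a product $w=g_{i_1}^{\pm1}\cdots g_{i_l}^{\pm1}$ with $l\geq1$ and consecutive indices distinct. Concatenating translates of the above geodesics gives a path from $y$ to $wy$. At each breakpoint its two directions are perpendicular to a panel and lie in distinct chambers. So the path is a geodesic and $w\neq1$.

Set $a=g_1(g_2g_3)g_1^{-1}$ and $b=g_2(g_1g_3)g_2^{-1}$. For $k\neq0$, the elements $a^k=g_1(g_2g_3)^kg_1^{-1}$ and $b^k=g_2(g_1g_3)^kg_2^{-1}$ are products of the above form, and so is every alternating product of such powers. Hence $a$ and $b$ generate a nonabelian free group.
\end{proof}

\end{document}
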